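\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{setspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\gr}{\operatorname{gr}}
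\newcommand{\eps}{\epsilon}
\newcommand{\half}{\tfrac12}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\spacing{1.2}
\noindent{\Large\bf The integral Hodge conjecture and isogenies:\\ a counterexample built from elliptic curves}\\

{\small
\begin{quote}
\noindent {\em Abstract.}
The integral Hodge conjecture for abelian varieties was disproved by Engel, de Gaay Fortman, and Schreieder, whose examples are very general members of families with at least nine parameters. We show that it already fails, both in codimension two and for curve classes, on a principally polarized fivefold that is isogenous to a product of elliptic curves and is defined over a field of transcendence degree one over $\Q$. In particular, the conjecture for curve classes is not invariant under isogeny. The obstruction lives in the orbit harmonics ring of six points over $\F_2$. The divided square of the polarization gives a function of degree two on these points, and an algebraic cycle would force this function to be linear.
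\end{quote} }

\section{Introduction}
Let $(A,\theta)$ be a principally polarized complex abelian variety of dimension $g$. Since $H^*(A;\Z)$ is an exterior algebra, $\theta$ has {\bf divided powers}
$$\theta^{[c]} := \theta^c/c!\;\in\; H^{2c}(A;\Z),$$
and these are Hodge classes. We call a cohomology class {\bf algebraic} if it is an integer combination of classes of subvarieties. The {\bf integral Hodge conjecture} for $A$ says that every integral Hodge class is algebraic. Its restriction to $H^{2g-2}(A;\Z)$ is the conjecture for {\bf curve classes}.

The conjecture holds when $g\leq 3$ \cite{Grabowski}. Beckmann and de Gaay Fortman proved it for curve classes on products of Jacobians, and hence on their direct factors \cite{BdGF}; see also \cite{Voisin}. In the other direction, Engel, de Gaay Fortman, and Schreieder proved that, if $A$ is very general and $g\geq 4$, then no odd multiple of $\theta^{[c]}$ is algebraic for $2\leq c\leq g-1$ \cite[Theorem 1.1]{EGFS}. They later treated the prime $3$ for sixfolds \cite{EGFS6}, and Engel and Schreieder treated all primes $p\leq (c+1)/2$ \cite{ES}.

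These results come from degenerations whose vanishing cycles form a regular matroid that is not cographic. Such a matroid has at least nine elements, and the conclusion concerns a very general fiber of a family with at least nine parameters \cite[Theorem 1.6]{EGFS}. The method does not apply to families isogenous to products of elliptic curves, where the matroid is a direct sum of matroids of rank one. This leaves two questions. Does the conjecture hold for abelian varieties that are isogenous to products of elliptic curves? Over how small a field can it fail?

We answer the first question in the negative, with an example defined over a finite extension of $\Q(t)$. As far as we know, no counterexample was previously available in the isogeny class of any product of Jacobians, or over any field of transcendence degree one.

\subsection{Products of elliptic curves}
We regard $\Qbar$ as a subfield of $\C$. Our main theorem is proved in Section \ref{sec:proof}.

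\begin{theorem}\label{main}
Let $E_1,E_2,E_3$ be pairwise non-isogenous elliptic curves over $\Qbar$. Suppose that $\Qbar$ has a place of odd residue characteristic at which none of their $j$-invariants is integral. Let $E$ be any complex elliptic curve with transcendental $j$-invariant. Then there is a principally polarized abelian fivefold $(A,\theta)$, isogenous to
$$E_1\times E_2\times E_3\times E\times E,$$
on which no odd multiple of $\theta^{[2]}$ or of $\theta^{[4]}$ is algebraic.
\end{theorem}

Every abelian variety in this isogeny class is defined over a finite extension of $\Q(j(E))$.

\begin{example}
Take $j(E_1)=1/3$, $j(E_2)=1/15$, $j(E_3)=1/21$, and $j(E)=\pi$. None of the first three invariants is integral at a place over $3$. The set of places at which the $j$-invariant fails to be integral depends only on the isogeny class, so $E_1$, $E_2$, and $E_3$ are pairwise non-isogenous.
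\end{example}

\begin{remark}
By \cite{BdGF}, the conjecture for curve classes holds on $E_1\times E_2\times E_3\times E\times E$ itself. Thus this property is not invariant under isogeny. It also follows that $A$ is not a direct factor of a product of Jacobians, although it is isogenous to such a product.
\end{remark}

Taking products and odd isogenies produces many more examples.

\begin{corollary}\label{dense}
Let $E_1,E_2,E_3,E$ be as in Theorem \ref{main}, and let $g\geq 5$. Consider the principally polarized abelian varieties that are isogenous to $E_1^{g-4}\times E_2\times E_3\times E^2$ and on which no odd multiple of $\theta^{[2]}$ or of $\theta^{[g-1]}$ is algebraic. They are dense in the moduli space for the Euclidean topology. If $g\geq 6$, the same is true when the condition is imposed on $\theta^{[c]}$ for all $2\leq c\leq g-1$.
\end{corollary}

\begin{remark}
Our obstruction only involves the prime $2$. We do not decide whether the conjecture can fail for an abelian variety over $\Qbar$, or for a fourfold isogenous to a product of elliptic curves.
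\end{remark}

\subsection{Orbit harmonics and the divided square}\label{sec:harmonics}
Given a finite subset $\cZ$ of a vector space over $\F_2$, let $R(\cZ)$ be the ring of functions from $\cZ$ to $\F_2$, and let $R_i(\cZ)$ consist of the restrictions of polynomials of degree at most $i$. The {\bf orbit harmonics ring} of $\cZ$ is
$$\gr R(\cZ) := \bigoplus_{i\geq 0}R_i(\cZ)/R_{i-1}(\cZ).$$
Crowley, Dorpalen-Barry, Henriques, and Proudfoot \cite{CDHP} compute the integral cohomology of a configuration space by turning classes into functions on a finite set of lattice points and filtering these functions by polynomial degree. In their dictionary, a divided square is represented by the quadratic function $\binom{\eta}{2}$. We use none of their theorems, but our argument resembles this dictionary in detecting a divided power by the degree of a function on a finite set.

The fivefold $A$ will contain an abelian threefold $B$ defined over $\Qbar$, with two quotients $B_1$ and $B_2$ on which $\theta$ becomes a principal polarization. Let $X$ be the double mapping cylinder of the isogenies
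$$B_1\longleftarrow B\longrightarrow B_2.$$
A {\bf lift} of $\theta^{[2]}$ is a class $\alpha\in H^4(X;\F_2)$ that restricts to the reduction of $\theta^{[2]}$ on both $B_1$ and $B_2$. In Section \ref{sec:square}, we define a set $\cZ\subset H_3(B;\F_2)$ of six points, together with a closed $4$-manifold mapping to $X$ for each point. Evaluating $\alpha$ on these manifolds gives a function $\Delta_\alpha\in R(\cZ)$.

\begin{proposition}\label{quadratic}
The ring $\gr R(\cZ)$ has Hilbert series $1+4t+t^2$. For every lift $\alpha$, the function $\Delta_\alpha$ represents the nonzero element of $R_2(\cZ)/R_1(\cZ)$.
\end{proposition}

\begin{proposition}\label{vanishing}
If $\theta^{[2]}$ is algebraic on $A$, then there is a lift $\alpha$ with $\Delta_\alpha=0$.
\end{proposition}

Proposition \ref{quadratic} is a statement about real tori, and we prove it in Section \ref{sec:six}. Proposition \ref{vanishing} is proved in Section \ref{sec:proof}.

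\subsection{Cusps and places}
Proposition \ref{vanishing} uses two kinds of degeneration. First, we send $E$ to two different cusps while keeping $B$ fixed. This shows that the restriction to $B$ of a cycle on $A$ descends, up to algebraic equivalence, to both $B_1$ and $B_2$. The two descents give a lift $\alpha$ that is supported over a divisor. Second, we reduce $B$ at six places of $\Qbar$, one for each point of $\cZ$, to show that such a lift has $\Delta_\alpha=0$. Because the second step uses places rather than parameters, only one transcendental is needed.

Both steps have precedents. Degenerating a very general elliptic factor is a method of Gabber \cite{Gabber}, which Benoist and Ottem \cite{BO} and Colliot-Th\'el\`ene \cite{CT} applied to the integral Hodge conjecture for products. Combining the limits of one cycle along several boundary divisors is central to \cite{EGFS}. Comparing the pullbacks of cycles on threefolds along different isogenies goes back to Nori \cite{Nori}. Using reduction at a place to detect cohomology at the generic point goes back to Bloch and Esnault \cite{BE}; see also \cite{Totaro}. The new ingredients are the space $X$, which records two descents at once, and the six cycles in it.

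\section{The divided square}\label{sec:square}
The purpose of this section is to define $\cZ$ and $\Delta_\alpha$ and to prove Proposition \ref{quadratic}. No complex structure is involved, and (co)homology has coefficients in $\F_2$ unless we say otherwise.

\subsection{Two overlattices}\label{sec:lattices}
Let $V=V_1\oplus V_2\oplus V_3$, where $V_a$ is a rational vector space with basis $m_a,n_a$. Let $\theta$ be the alternating form on $V$ for which the summands are orthogonal and $\theta(m_a,n_a)=1$. Let $\Lambda\subset V$ be the lattice with basis
\begin{align*}
e_1&=2m_1, & e_3&=2m_2, & e_5&=m_1+m_2+m_3,\\
e_2&=n_1-n_3, & e_4&=n_2-n_3, & e_6&=n_3.
\end{align*}
In terms of the dual basis $x_1,\ldots,x_6$, we have $\theta=\beta_1+\beta_2+\beta_3$, where
$$\beta_1=2x_1\wedge x_2,\qquad \beta_2=2x_3\wedge x_4,\qquad \beta_3=x_5\wedge x_6.$$
Consider the lattices
$$\Lambda_1:=\Lambda+\Z\half e_1+\Z\half e_3,\qquad \Lambda_2:=\Lambda+\Z\half e_2+\Z\half e_4,\qquad \bar\Lambda:=\Lambda_1+\Lambda_2.$$
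Each $\beta_j$ is integral on both $\Lambda_1$ and $\Lambda_2$, and $\theta$ is unimodular on both. Since $\beta_j\wedge\beta_j=0$, we have
\begin{equation}\label{elementary}
\theta^{[2]}=\beta_1\wedge\beta_2+\beta_1\wedge\beta_3+\beta_2\wedge\beta_3.
\end{equation}

Define real tori $B:=V_\R/\Lambda$, $B_i:=V_\R/\Lambda_i$, and $\bar B:=V_\R/\bar\Lambda$. The projection $\pi_i:B\to B_i$ has kernel $C_i:=\Lambda_i/\Lambda\cong(\Z/2)^2$. The double mapping cylinder $X$ is obtained from $B\times[1,2]$ by attaching $B\times\{i\}$ to $B_i$ along $\pi_i$. It has a Mayer--Vietoris sequence
\begin{equation}\label{MV}
H^{r-1}(B)\overset{\delta}{\longrightarrow}H^r(X)\longrightarrow H^r(B_1)\oplus H^r(B_2)\longrightarrow H^r(B).
\end{equation}
If $\beta$ is an alternating $2$-form that is integral on $\Lambda_1$ and $\Lambda_2$, then \eqref{MV} provides a class $\tilde\beta\in H^2(X)$ that restricts to the reduction of $\beta$ on both $B_1$ and $B_2$. We choose one such class for each $\beta$. By Equation \eqref{elementary},
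$$\alpha_0:=\tilde\beta_1\tilde\beta_2+\tilde\beta_1\tilde\beta_3+\tilde\beta_2\tilde\beta_3$$
is a lift of $\theta^{[2]}$. By \eqref{MV}, every lift has the form $\alpha_0+\delta\mu$ with $\mu\in H^3(B)$.

\subsection{Frames}\label{sec:frames}
We define a {\bf frame} to be a triple $f=(f_1,f_2,f_3)$ of linearly independent elements of $\Lambda$ with $f_1\in2\Lambda_1$ and $f_2\in 2\Lambda_2$. Let $T$, $T_1$, $T_2$, and $\bar T$ be the quotients of the real span of $f$ by the lattices with bases
$$(f_1,f_2,f_3),\qquad(\half f_1,f_2,f_3),\qquad(f_1,\half f_2,f_3),\qquad(\half f_1,\half f_2,f_3),$$
respectively. These tori map compatibly to $B$, $B_1$, $B_2$, and $\bar B$. The double mapping cylinder $X_f$ of $T_1\leftarrow T\to T_2$ therefore maps to $X$.

Let $S_j:=\R f_j/\Z f_j$. For $j\in\{1,2\}$, the mapping cylinder of $S_j\to\R f_j/\Z\half f_j$ is a M\"obius band $M_j$ with boundary $S_j$, and we denote its core circle by $\gamma_j$. We then have
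$$X_f=N\times S_3,\qquad\text{where}\qquad N:=(M_1\times S_2)\cup_{S_1\times S_2}(S_1\times M_2).$$
In particular, $X_f$ is a closed $4$-manifold. Let $[X_f]\in H_4(X)$ be the image of its fundamental class. The hypersurface $T$ separates $X_f$ into the two mapping cylinders, so the Mayer--Vietoris boundary of $[X_f]$ is the class
$$z_f:=f_1\wedge f_2\wedge f_3\;\in\;\textstyle\bigwedge^3(\Lambda/2\Lambda)=H_3(B)$$
of $T$. In other words,
\begin{equation}\label{linear}
\langle\delta\mu,[X_f]\rangle=\langle\mu,z_f\rangle\qquad\text{for all $\mu\in H^3(B)$.}
\end{equation}

For a $2$-form $\beta$ that is integral on $\Lambda_1$ and $\Lambda_2$, define integers
$$r_f(\beta):=\half\beta(f_1,f_2)\qquad\text{and}\qquad s_f(\beta):=\half\beta(f_1+f_2,f_3).$$

\begin{lemma}\label{product}
For any two such forms $\beta$ and $\beta'$, we have
$$\langle\tilde\beta\tilde\beta',[X_f]\rangle\equiv r_f(\beta)s_f(\beta')+r_f(\beta')s_f(\beta)\pmod 2.$$
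\end{lemma}

\begin{proof}
The circle $S_j$ is null-homologous modulo $2$ in $M_j$, so the Mayer--Vietoris sequence of $N$ shows that $\gamma_1,\gamma_2$ is a basis for $H_1(N)$. Let $u_1,u_2\in H^1(N)$ be the dual basis. Consider the surfaces $\Sigma_1:=\gamma_1\times S_2$ and $\Sigma_2:=S_1\times\gamma_2$ in $N$. The core of a M\"obius band has self-intersection $1$, and the two halves of $N$ have disjoint interiors. Thus $\Sigma_i\cdot\gamma_j$ is $1$ if $i=j$ and $0$ otherwise, which means that $u_i$ is Poincar\'e dual to $\Sigma_i$.

Let $\sigma$ be the generator of $H^1(S_3)$. The pullback of $\tilde\beta$ to $N\times S_3$ has the form
$$b+(c_1u_1+c_2u_2)\,\sigma$$
with $b\in H^2(N)$ and $c_1,c_2\in\F_2$. The tori $\Sigma_i$ and $\gamma_i\times S_3$ both lie in $T_i$, which maps to $B_i$, where $\tilde\beta$ agrees with $\beta$. Evaluating on them gives
$$\langle u_ib,[N]\rangle=\langle b,[\Sigma_i]\rangle=\half\beta(f_1,f_2)\qquad\text{and}\qquad c_i=\half\beta(f_i,f_3).$$
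Define $b',c_1',c_2'$ similarly for $\beta'$. Since $H^4(N)=0$ and $\sigma^2=0$, we have
$$\langle\tilde\beta\tilde\beta',[X_f]\rangle=\big\langle(c_1'u_1+c_2'u_2)\,b+(c_1u_1+c_2u_2)\,b',\,[N]\big\rangle,$$
which is the stated expression.
\end{proof}

\subsection{Six points}\label{sec:six}
Let $(a,b,c)$ be a cyclic permutation of $(1,2,3)$, and let $\eps\in\{0,1\}$. We define $f(a,\eps)$ to be the triple
$$f_1=2m_a,\qquad f_2=n_b-n_c+2\eps(m_a+m_b-m_c),\qquad f_3=n_c+2\eps m_c.$$
Its rational span is
\begin{equation}\label{span}
\Q m_a\;\oplus\;\Q(n_b+2\eps m_b)\;\oplus\;\Q(n_c+2\eps m_c),
\end{equation}
which is the sum of one line from each of $V_1$, $V_2$, and $V_3$. The vectors $2m_a$ and $n_a$ lie in $\Lambda$, and so does $m_a+m_b-m_c=e_5-2m_c$. Modulo $2\Lambda$, the six triples are as follows.
\begin{equation}\label{table}
\begin{array}{c|ccc}
a & f_1 & f_2 & f_3\\ \hline
1 & e_1 & e_4 & e_6+\eps(e_1+e_3)\\
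2 & e_3 & e_2 & e_2+e_6+\eps e_1\\
3 & e_1+e_3 & e_2+e_4 & e_4+e_6+\eps e_3
\end{array}
\end{equation}
In particular, all six are frames. Write $z_{a,\eps}:=z_{f(a,\eps)}$, and let $\cZ\subset H_3(B)$ be the set of these points.

\begin{lemma}\label{circuit}
The six points $z_{a,\eps}$ sum to zero, and they satisfy no other nontrivial linear relation.
\end{lemma}

\begin{proof}
Modulo $\bigwedge^3\langle e_1,e_2,e_3,e_4\rangle$, the point $z_{a,\eps}$ is equal to $f_1\wedge f_2\wedge e_6$. This does not depend on $\eps$, and the three values are linearly independent. Any relation is therefore a relation among the three vectors $z_{a,0}+z_{a,1}$. By \eqref{table}, these are
$$e_1\wedge e_3\wedge e_4,\qquad e_1\wedge e_3\wedge e_2,\qquad\text{and}\qquad e_1\wedge e_3\wedge(e_2+e_4).$$
They span a plane and sum to zero.
\end{proof}

In particular, the six points are distinct. For any $\alpha\in H^4(X)$, we define $\Delta_\alpha\in R(\cZ)$ by
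$$\Delta_\alpha(z_{a,\eps}):=\langle\alpha,[X_{f(a,\eps)}]\rangle.$$

\begin{proof}[Proof of Proposition \ref{quadratic}]
By Lemma \ref{circuit}, a function on $\cZ$ is the restriction of a linear function if and only if its six values sum to zero. The constant function $1$ has this property, so $R_1(\cZ)$ is the hyperplane of functions with sum zero. The indicator function of a point is a product of the indicator functions of two pairs of points, so $R_2(\cZ)=R(\cZ)$. This gives the Hilbert series.

By Equation \eqref{linear}, adding $\delta\mu$ to $\alpha$ changes $\Delta_\alpha$ by an element of $R_1(\cZ)$. It therefore remains to show that the values of $\Delta_{\alpha_0}$ sum to $1$. Fix one of the six frames $f$, and write $r_j:=r_f(\beta_j)$ and $s_j:=s_f(\beta_j)$. Lemma \ref{product} gives
\begin{equation}\label{delta}
\Delta_{\alpha_0}(z_f)\equiv\sum_{i\neq j}r_is_j\pmod 2.
\end{equation}
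The coordinates $x_5$ and $x_6$ are even on both $f_1$ and $f_2$, so $r_3$ is even. The parities of $r_1,r_2,s_1,s_2$ depend only on $f$ modulo $2\Lambda$, so they can be read from \eqref{table}.

If $a=1$ or $a=2$, then $r_1$ and $r_2$ are even, and the sum \eqref{delta} vanishes. If $a=3$, then $r_1$ and $r_2$ are odd, and the sum is congruent to
$$s_1+s_2\equiv(x_1\wedge x_2+x_3\wedge x_4)\big(e_1+e_2+e_3+e_4,\;e_4+e_6+\eps e_3\big)\equiv1+\eps.$$
Thus $\Delta_{\alpha_0}$ is the indicator function of the point $z_{3,0}$.
\end{proof}

\begin{remark}
The right-hand side of \eqref{delta} is the bilinear form attached to the second elementary symmetric function. On vectors with entries in $\{0,1\}$, that function is $\binom{\eta}{2}$, where $\eta$ is the sum of the entries. This is the form that the binomial coefficient of Section \ref{sec:harmonics} takes here.
\end{remark}

\section{Algebraic cycles}
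We now fix $E_1,E_2,E_3,E$ as in Theorem \ref{main}. Our aim is to realize the tori of Section \ref{sec:square} as abelian threefolds, to construct $A$, and to prove Proposition \ref{vanishing}.

\subsection{Toric subspaces}\label{sec:toric}
Let $Y$ be an abelian variety over $\Qbar$, and let $v$ be a place of $\Qbar$ of odd residue characteristic, with valuation ring $\cO_v$. We say that $Y$ is {\bf toric} at $v$ if it is the generic fiber of a semi-abelian scheme $\cY$ over $\cO_v$ whose closed fiber is a torus. In that case,
$$L_v(Y):=\varprojlim\,\cY[2^n](\cO_v)\;\subset\;T_2Y=H_1(Y;\Z_2)$$
is a saturated submodule of rank $\dim Y$. We call its span in $H_1(Y;\Q_2)$ the {\bf toric subspace} at $v$. The property of being toric and the toric subspace are both compatible with products and isogenies \cite[Expos\'e IX, Section 2]{SGA7}. An elliptic curve is toric at $v$ if and only if its $j$-invariant is not integral at $v$.

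Let $V_a:=H_1(E_a;\Q)$.

\begin{lemma}\label{places}
There are bases $m_a,n_a$ of $V_a$ with the following properties.
\begin{enumerate}
\item The alternating form on $V_a$ that takes the value $1$ on $(m_a,n_a)$ is a positive multiple of the polarization of $E_a$.
\item For any choice of vectors $\ell_a\in\{m_a,\,n_a,\,n_a+2m_a\}$ for $a=1,2,3$, there is a place of odd residue characteristic at which each $E_a$ is toric with toric subspace $\Q_2\ell_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a number field $k$ over which the three curves are defined. They do not have complex multiplication, since their $j$-invariants are not algebraic integers. We use the open image theorem of Serre and Ribet \cite{Serre,Ribet}; see \cite[Theorem 1.1]{Lombardo} for an explicit version. It says that, for pairwise non-isogenous elliptic curves without complex multiplication, the image of $\Gal(\Qbar/k)$ in $\prod_a\operatorname{GL}(T_2E_a)$ contains an open subgroup of $\prod_a\operatorname{SL}(T_2E_a)$.

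Let $v$ be a place as in Theorem \ref{main}. An element $\sigma\in\Gal(\Qbar/k)$ carries the toric line of $E_a$ at $v$ to the toric line at $\sigma v$. Hence there are nonempty open subsets $O_a\subset\mathbb{P}(V_a\otimes\Q_2)$ such that every point of $O_1\times O_2\times O_3$ is the triple of toric lines at some conjugate of $v$.

Choose $w_a\in V_a$ spanning a line in $O_a$, and choose a basis $m_a,n_a$ of $V_a$ with both vectors $2$-adically close to $w_a$. Then $m_a$, $n_a$, and $n_a\pm2m_a$ all span lines in $O_a$. After replacing $m_a$ with $-m_a$ if necessary, both properties hold.
\end{proof}

We apply the constructions of Section \ref{sec:lattices} to these bases. The tori $B$, $B_1$, $B_2$, and $\bar B$ become abelian threefolds isogenous to $E_1\times E_2\times E_3$, and are therefore defined over $\Qbar$. The form $\theta$ is a polarization of $B$ with kernel $C_1\oplus C_2$, and it is a principal polarization of $B_1$ and of $B_2$. By Lemma \ref{places} and Equation \eqref{span}, each of the six frames $f(a,\eps)$ spans the toric subspace of $\bar B$ at some place.

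\subsection{The family}
Let $\cE\to\mathbb{A}^1$ be the group scheme given by the smooth locus of the Legendre family
$$y^2=x(x-1)(x-\lambda).$$
Its fiber $\cE_\lambda$ is an elliptic curve for $\lambda\notin\{0,1\}$, and it is isomorphic to $\Gm$ for $\lambda\in\{0,1\}$. Put $\lambda_1:=0$ and $\lambda_2:=1$. The point $P_1:=(1,0)$ defines a $2$-torsion section of $\cE$ over $\mathbb{A}^1\setminus\{\lambda_2\}$, and $P_2:=(0,0)$ defines one over $\mathbb{A}^1\setminus\{\lambda_1\}$. Thus $P_i$ avoids the node at $\lambda_i$.

Over $\mathbb{A}^1\setminus\{0,1\}$, define an isomorphism $\phi$ from $C_1\oplus C_2$ to $\cE[2]\times\cE[2]$ by
$$\half e_1\mapsto(P_1,0),\qquad\half e_2\mapsto(P_2,0),\qquad\half e_3\mapsto(0,P_1),\qquad\half e_4\mapsto(0,P_2).$$
Let $\cA\to\mathbb{A}^1\setminus\{0,1\}$ be the abelian scheme over $\Qbar$ with fibers
$$\cA_\lambda:=(B\times\cE_\lambda\times\cE_\lambda)\big/\{(c,\phi(c))\mid c\in C_1\oplus C_2\}.$$
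Equip $B\times\cE_\lambda\times\cE_\lambda$ with the product of $\theta$ and twice the principal polarization of each elliptic factor. The map $\phi$ takes a symplectic basis to a symplectic basis, and both commutator pairings take values in $\{\pm1\}$. The graph of $\phi$ is therefore a maximal isotropic subgroup of the kernel of this polarization, which consequently descends to a principal polarization of $\cA_\lambda$. We again denote it by $\theta$, since its restriction along the inclusion $B\to\cA_\lambda$ is our earlier $\theta$.

We have $E\cong\cE_{\lambda_0}$ for some transcendental number $\lambda_0$, and we define
$$A:=\cA_{\lambda_0}.$$

\subsection{Two cusps}
In this section, all varieties are considered over $\C$ unless we say otherwise.

\begin{lemma}\label{descent}
Suppose that $\theta^{[2]}$ is algebraic on $A$. Then there are cycles $\zeta_i$ of codimension two on $B_i$, each of class $\theta^{[2]}$, such that $\pi_1^*\zeta_1$ and $\pi_2^*\zeta_2$ are algebraically equivalent on $B$.
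\end{lemma}

\begin{proof}
A cycle of class $\theta^{[2]}$ on $A$ is defined over a finitely generated extension of $\Qbar(\lambda_0)$. It therefore spreads out over a smooth irreducible variety over $\Qbar$ with a map to $\mathbb{A}^1\setminus\{0,1\}$. This map is dominant because $\lambda_0$ is transcendental. The class of the cycle is locally constant, so it is $\theta^{[2]}$ on every complex fiber. Restricting to a curve, we obtain a smooth connected complex curve $S$, a nonconstant map $S\to\mathbb{A}^1\setminus\{0,1\}$, and a class $Z\in\CH^2(\cA_S)$ whose restriction to each fiber has class $\theta^{[2]}$.

Choose a point $s_i$ of the smooth completion of $S$ that lies over $\lambda_i$, and let $S^{(i)}:=S\cup\{s_i\}$. The subgroup $\phi(C_i)$ is generated by $(P_i,0)$ and $(0,P_i)$, and these sections extend over $s_i$. We may therefore form the quotient
$$\cA^{(i)}:=\big(B\times(\cE\times_{\mathbb{A}^1}\cE)_{S^{(i)}}\big)\big/\{(c,\phi(c))\mid c\in C_i\}.$$
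It is smooth over $S^{(i)}$, since the action is free. It receives a map from $B\times S^{(i)}$, and over $S$ it maps to $\cA_S$ compatibly with the maps from $B\times S$.

Pull $Z$ back to $\cA^{(i)}_S$, and extend it to a class $Z^{(i)}\in\CH^2(\cA^{(i)})$ by taking closures. Let $W^{(i)}\in\CH^2(B\times S^{(i)})$ be the pullback of $Z^{(i)}$. For any $s\in S$, both $W^{(1)}_s$ and $W^{(2)}_s$ are equal to the restriction of $Z_s$ to $B$. Since $S^{(1)}$ and $S^{(2)}$ are connected, the classes $W^{(1)}_{s_1}$ and $W^{(2)}_{s_2}$ are algebraically equivalent, and both have cohomology class $\theta^{[2]}$.

The fiber of $\cA^{(i)}$ over $s_i$ is $(B\times\Gm^2)/C_i$. This is a $\Gm^2$-torsor over $B_i$, and the composition
$$B\longrightarrow(B\times\Gm^2)/C_i\longrightarrow B_i$$
is $\pi_i$. A $\Gm^2$-torsor is an open subset of a vector bundle, so pullback from $B_i$ is surjective on Chow groups. Thus $Z^{(i)}_{s_i}$ is the pullback of the class of a cycle $\zeta_i$ on $B_i$, and $W^{(i)}_{s_i}=\pi_i^*\zeta_i$. Finally, $\pi_i^*$ is injective on integral cohomology, so $\zeta_i$ has class $\theta^{[2]}$.
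\end{proof}

Let $q:X\to\bar B$ be the map induced by the projections from $B$, $B_1$, and $B_2$ to $\bar B$.

\begin{lemma}\label{support}
Suppose that $\theta^{[2]}$ is algebraic on $A$. Then there are a lift $\alpha\in H^4(X;\F_2)$ and a nonempty Zariski open subset $\bar U\subset\bar B$ such that $\alpha$ vanishes on $q^{-1}(\bar U)$.
\end{lemma}

\begin{proof}
Let $\zeta_1$ and $\zeta_2$ be as in Lemma \ref{descent}. An algebraic equivalence between $1$-cycles sweeps out a subset of dimension at most two. Hence there is a proper closed subset $D\subset B$ that contains the supports of $\pi_1^*\zeta_1$ and $\pi_2^*\zeta_2$, and on which these two cycles are homologous.

Let $\bar U$ be the complement of the image of $D$ in $\bar B$. Let $U$, $U_1$, and $U_2$ be its preimages in $B$, $B_1$, and $B_2$. Then $\zeta_i$ has a cycle class in $H^4(B_i,U_i;\F_2)$, and the two classes have the same pullback to $H^4(B,U;\F_2)\cong H_2(B\setminus U;\F_2)$. The space $q^{-1}(\bar U)$ is the double mapping cylinder of $U_1\leftarrow U\to U_2$, so we have an exact sequence
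$$H^4(X,q^{-1}(\bar U);\F_2)\longrightarrow H^4(B_1,U_1;\F_2)\oplus H^4(B_2,U_2;\F_2)\longrightarrow H^4(B,U;\F_2).$$
Choose a preimage of the pair of cycle classes, and let $\alpha$ be its image in $H^4(X;\F_2)$.
\end{proof}

\subsection{The generic point}
The next lemma says that a class that vanishes generically must vanish on any torus lying in a toric subspace. The argument is standard, but we need it with twisted coefficients.

\begin{lemma}\label{generic}
Let $Y$ be an abelian variety over $\Qbar$ that is toric at $v$, and let $F\subset H_1(Y;\Z)$ be a sublattice contained in the toric subspace. Let $\cK$ be a bounded complex of local systems of finite $\F_2$-vector spaces on $Y(\C)$, on which $H_1(Y;\Z)$ acts through a finite $2$-group. If a class $\alpha\in H^*(Y(\C);\cK)$ vanishes on a nonempty Zariski open subset of $Y_\C$, then its pullback to the torus $F_\R/F$ is zero.
\end{lemma}

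\begin{proof}
Write $L:=L_v(Y)$ and $d:=\dim Y$. With these coefficients, the cohomology of a lattice agrees with the continuous cohomology of its pro-$2$ completion. We may thus regard $\alpha$ as an element of $H^*(T_2Y;\cK)$. Since $L$ is saturated, it contains $F$, and it suffices to show that $\alpha$ restricts to zero on $L$.

Let $\Gamma$ be the absolute Galois group of the function field $\C(Y)$. The tower of multiplication maps $[2^n]:Y\to Y$ defines a homomorphism $\chi:\Gamma\to T_2Y$. By hypothesis and the comparison between Betti and \'etale cohomology, we have $\chi^*\alpha=0$. We will be done if we can find a closed subgroup $I\subset\Gamma$ that $\chi$ maps isomorphically onto $L$.

Extend $\cO_v$ to a valuation ring $\cO$ of $\C$. Its value group is divisible, and its residue field $\kappa$ is algebraically closed of odd characteristic. Let $\cY$ now denote the semi-abelian model over $\cO$, with closed fiber $\Gm^d$. Since $\cY$ is smooth, its local ring $\cO'$ at the generic point of the closed fiber is a valuation ring of $\C(Y)$. It has the same value group as $\cO$, and its residue field is $\kappa(y_1,\ldots,y_d)$.

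The map $[2^n]:\cY\to\cY$ is \'etale and quasi-finite. Pull it back to the henselization of $\cO'$. The finite part of this pullback is a torsor under $\cY[2^n](\cO)=L/2^nL$, and its closed fiber is the cover obtained by extracting $2^n$-th roots of $y_1,\ldots,y_d$. It follows that $\chi$ maps the decomposition group of $\cO'$ into $L$, and that on this group it is the Kummer character of $y_1,\ldots,y_d$.

Compose $\cO'$ with the lexicographic monomial valuation on $\kappa(y_1,\ldots,y_d)$, and let $I$ be a Sylow $2$-subgroup of the decomposition group of the composite valuation. The Kummer covers are totally ramified for the monomial valuation, so $\chi(I)=L$. On the other hand, the composite valuation has residue field $\kappa$, and its value group is an extension of a divisible group by $\Z^d$. By ramification theory \cite[Chapter 5]{EP}, its decomposition group is equal to its inertia group, and $I\cong\Z_2^d$. A surjection from $\Z_2^d$ to $L\cong\Z_2^d$ is an isomorphism.
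\end{proof}

\subsection{The main theorem}\label{sec:proof}
It remains to put the two degenerations together.

\begin{proof}[Proof of Proposition \ref{vanishing}]
Let $\alpha$ and $\bar U$ be as in Lemma \ref{support}. Write $\rho:B\to\bar B$ and $\rho_i:B_i\to\bar B$ for the projections. The map $q:X\to\bar B$ is a fiber bundle whose fiber is a finite graph, with vertices given by the fibers of $\rho_1$ and $\rho_2$ and edges given by the fiber of $\rho$. Thus $Rq_*\F_2$ is represented by the complex of cellular cochains
$$\cK:=\big[\,\rho_{1*}\F_2\oplus\rho_{2*}\F_2\longrightarrow\rho_*\F_2\,\big].$$
The fundamental group of $\bar B$ acts on $\cK$ through the $2$-group $C_1\oplus C_2$. We may regard $\alpha$ as a class in $H^4(\bar B;\cK)$ that vanishes on $\bar U$.

Let $f$ be one of the six frames, and let $\bar T\to\bar B$ be the corresponding torus from Section \ref{sec:frames}. We saw in Section \ref{sec:toric} that $f$ spans the toric subspace of $\bar B$ at some place. By Lemma \ref{generic}, the pullback of $\alpha$ to
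$$H^4(\bar T;\cK)=H^4(X\times_{\bar B}\bar T;\F_2)$$
is zero. The map $X_f\to X$ factors through $X\times_{\bar B}\bar T$, so $\Delta_\alpha(z_f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By construction, $A$ is principally polarized and isogenous to $E_1\times E_2\times E_3\times E\times E$. Proposition \ref{quadratic} says that $\Delta_\alpha\neq0$ for every lift $\alpha$, so Proposition \ref{vanishing} implies that $\theta^{[2]}$ is not algebraic. Since $2\theta^{[2]}=\theta^2$ is algebraic, no odd multiple of $\theta^{[2]}$ is algebraic.

For curve classes, we use divided powers for the Pontryagin product $*$, as in \cite{MP}. If $C\subset A$ is an irreducible curve, then $[C]^{*j}/j!$ is the pushforward of the fundamental class of the symmetric power $\operatorname{Sym}^jC$ along the sum map, and is therefore algebraic. By the multinomial theorem, $\gamma^{*3}/3!$ is algebraic for every algebraic curve class $\gamma$. In a symplectic basis, $\theta^{[4]}$ is Poincar\'e dual to the sum of five coordinate $2$-tori, and $\theta^{[2]}$ is dual to the sum of the products of three of them. Thus
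$$\big(m\theta^{[4]}\big)^{*3}\big/3!=m^3\theta^{[2]}.$$
If $m\theta^{[4]}$ is algebraic, then so is $m^3\theta^{[2]}$, and $m$ must be even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Let $A':=A\times E_1^{g-5}$, with the product polarization. For $0\leq j\leq g-5$, restricting to $A\times E_1^j$ and pushing forward to $A$ takes $\theta^{[c]}$ to $\theta^{[c-j]}$. By Theorem \ref{main}, no odd multiple of $\theta^{[c]}$ is algebraic on $A'$ if $2\leq c\leq g-3$ or $4\leq c\leq g-1$. This includes $c=2$ and $c=g-1$, and when $g\geq6$ it includes every $c$ between them.

Let $\Z_{(2)}$ be the ring of rational numbers with odd denominator. For any element $h$ of $\Sp(H_1(A';\Z_{(2)}))$, the lattice $h\cdot H_1(A';\Z)$, with the same complex structure and the same form, defines a principally polarized abelian variety $A'_h$. Multiplication by a suitable odd integer $n$ gives an isogeny $A'\to A'_h$, along which $\theta^{[c]}$ pulls back to $n^{2c}\theta^{[c]}$. Hence $A'_h$ inherits the stated property from $A'$. The group $\Sp_{2g}(\R)$ is generated by its root subgroups, so $\Sp_{2g}(\Z_{(2)})$ is dense in it. Since $\Sp_{2g}(\R)$ acts transitively on the Siegel upper half space, the varieties $A'_h$ are dense in the moduli space.
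\end{proof}

\end{document}
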